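\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}
\title[$L$-spaces and non-Haken manifolds of simplest type]{$L$-spaces and non-Haken manifolds among arithmetic three-manifolds of simplest type}
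\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, outside finitely many commensurability classes, every closed arithmetic hyperbolic $3$-manifold of simplest type is Haken, and has a cover of degree at most two with large first Betti number. We also show that the rational homology spheres of simplest type, and in particular the $L$-spaces, are defined over only finitely many totally real fields, addressing a question of Agol and Lin. The proofs use base change, together with a count of Hilbert modular forms which is uniform in the degree of the field.
\end{abstract}

\maketitle

\section{Introduction}
In \cite[\textsection 5]{AL}, Agol and Lin asked which commensurability classes of compact hyperbolic $3$-manifolds of simplest type contain $L$-spaces. The question comes from their work on LeBrun's conjecture \cite{LeBrun}. They produce hyperbolic $4$-manifolds with vanishing Seiberg-Witten invariants by realizing an $L$-space, which is also a $\Z/2$-homology sphere, as a totally geodesic hypersurface of an arithmetic $4$-manifold, and every such hypersurface is of simplest type. (See \cite{BFS, LM25, LM26} for later work on the conjecture.) We prove that the manifolds needed for this construction are scarce, and that the same is true of non-Haken manifolds. All $3$-manifolds will be closed, connected and orientable.

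\begin{theorem}\label{main}
For every $b\geq0$, only finitely many commensurability classes of arithmetic hyperbolic $3$-manifolds of simplest type contain a manifold all of whose covers of degree at most two have $b_1\leq b$. Furthermore, only finitely many of these commensurability classes of simplest type contain a non-Haken manifold, or a manifold $Y$ with $\dim H_1(Y;\Z/2)\leq b$.
\end{theorem}

For most classes no cover is needed. A class of simplest type is given by a quadratic form over a totally real field $F$, whose discriminant we denote by $d_F$. Its invariant trace field is a quadratic extension $K$ of $F$, and the finite primes of $K$ ramifying in its quaternion algebra are the divisors of a squarefree ideal $D$ of $F$, of norm $\N D$.

\begin{theorem}\label{fields}
There is a finite list of pairs $(F,D)$ such that every arithmetic hyperbolic $3$-manifold $Y$ of simplest type whose pair is not on the list satisfies
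\begin{equation*}
b_1(Y)\geq (d_F\cdot \N D)^{1/6}.
\end{equation*}
In particular, the $L$-spaces of simplest type are defined over finitely many totally real fields.
\end{theorem}

\begin{cor}\label{fourdim}
For all but finitely many totally real fields $F$, no closed arithmetic hyperbolic $4$-manifold defined over $F$ contains an immersed totally geodesic rational homology sphere.
\end{cor}

In these statements the degree of $F$ is not bounded, and the manifolds are not assumed to be congruence. Both theorems hold more generally for the arithmetic manifolds which are commensurable with their mirror image. They do not answer the question of Agol and Lin completely, since a single exceptional pair $(F,D)$ allows infinitely many fields $K$. For all but finitely many of these $K$ we show that the manifolds are Haken and have large homology modulo $2$, but we cannot exclude that some are $L$-spaces.

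Millson \cite{Millson} showed that a manifold of simplest type has some finite cover with $b_1>0$. Base change was used to produce such covers by Labesse and Schwermer \cite{LS} and Rajan \cite{Rajan}, and Kionke and Schwermer \cite{KS} studied the growth of $b_1$ in congruence towers. In these works the commensurability class is fixed and the level is allowed to grow. We have to work instead with all the maximal lattices of a varying class. The closest precedent is the computation by Finis, Grunewald and Tirao \cite{FGT} of the base change part of the cohomology of the Bianchi groups, from which we take the idea of using forms whose ramification disappears over $K$. We also use the genus bound of Zograf in the way of Long, Maclachlan and Reid \cite{LMR}, and class number estimates in the style of Borel \cite{Borel}. The main difficulty is that a dihedral automorphic form can vanish identically on the quotient by a given maximal lattice, so that we must show, uniformly in $F$, that most of the forms we count are not dihedral.

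\vspace{0.3cm}
\section{A non-vanishing criterion for the first Betti number}
We refer to \cite{MR} for the background on arithmetic $3$-manifolds. A commensurability class of closed arithmetic hyperbolic $3$-manifolds is determined by a number field $K\subset\C$ with exactly one complex place, and a division quaternion algebra $B$ over $K$ which ramifies at all real places. Let $G$ be the algebraic group over $K$ with $G(K)=B^\times/K^\times$. The fundamental group of every manifold in the class is conjugate into $G(K)$, this being the commensurator \cite[\textsection 8.4]{MR}.

\begin{definition}
We say that the class is \emph{symmetric} if $K$ is a quadratic extension of $F=K\cap\R$, and the set of finite primes which ramify in $B$ is invariant under $\mathrm{Gal}(K/F)$. This set then consists of the primes dividing a squarefree ideal $D$ of $F$, and we call $(F,D)$ the \emph{base} of the class.
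\end{definition}

The field $F$ is totally real, and $(F,D)\neq(\Q,1)$ because $B$ is a division algebra. Classes of simplest type are symmetric, and $F$ is the field over which the quadratic form is defined \cite[\textsection 9.5 and \textsection 10.2]{MR}. As reversing the orientation replaces $(K,B)$ with its complex conjugate, every class which contains its mirror image is symmetric. We will prove Theorems \ref{main} and \ref{fields} for all symmetric classes.

Recall that a cuspidal automorphic representation $\pi$ of $\GL_2$ is \emph{dihedral} if $\pi\cong\pi\otimes\eta$ for some Hecke character $\eta\neq1$.

\begin{definition}
Let $F$ be a totally real field and $D$ a squarefree ideal. We denote by $\cS(F,D)$ the set of cuspidal automorphic representations $\pi$ of $\GL_2(\A_F)$ with trivial central character such that
\begin{enumerate}
\item at every real place, $\pi$ is the discrete series of weight two;
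\item at every prime dividing $D$, $\pi$ is the (untwisted) Steinberg representation;
\item at all other primes, $\pi$ is unramified.
\end{enumerate}
For a prime $p\nmid 2D$ of $F$, we define $\cS(F,D,p)$ in the same way, except that at $p$ we require that the restriction of the Langlands parameter to inertia be $\theta\oplus\theta^{-1}$, where $\theta$ is a tame character of order four. We denote by $\nu(F,D)$ and $\nu(F,D,p)$ the numbers of non-dihedral elements of these sets, counted up to twisting by Hecke characters.
\end{definition}

For a homomorphism $\chi:\pi_1(Y)\to\{\pm1\}$, we write $\C_\chi$ for the associated local system.

\begin{prop}\label{criterion}
Let $Y$ be any manifold in a symmetric class with base $(F,D)$ and invariant trace field $K$.
\begin{enumerate}
\item[(a)] We have $b_1(Y)\geq\nu(F,D)$.
\item[(b)] If a prime $p\nmid 2D$ of $F$ ramifies in $K$, there is a homomorphism $\chi:\pi_1(Y)\to\{\pm1\}$ with $\dim H^1(Y;\C_\chi)\geq\nu(F,D,p)$.
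\end{enumerate}
\end{prop}

\begin{proof}
We prove the two statements together. Choose non-dihedral representations $\pi_1,\dots,\pi_\nu$ in $\cS(F,D)$, respectively in $\cS(F,D,p)$, no two of which are twists of each other, and let $\Pi_i$ be the base change of $\pi_i$ to $K$ \cite{Langlands}. It is cuspidal, because $\pi_i$ is not dihedral, and it has trivial central character. We claim that, for a Hecke character $\eta$ of $K$,
\begin{equation}\label{notwist}
\Pi_i\cong\Pi_j\otimes\eta\quad\Longrightarrow\quad i=j\ \text{ and }\ \eta=1.
\end{equation}
By \cite{GJ}, the adjoint lift to $\GL_3$ of a cuspidal representation is cuspidal exactly when the representation is not dihedral. Let $\varepsilon$ be the quadratic character of $K/F$. The representation $\Ad(\pi_i)$ has trivial central character, while $\Ad(\pi_j)\otimes\varepsilon$ has central character $\varepsilon$, so they are never isomorphic. By \cite[Chapter 3, Theorem 4.2]{AC}, the base change $\Ad(\Pi_i)$ of $\Ad(\pi_i)$ is therefore cuspidal, and $\Ad(\Pi_i)\cong\Ad(\Pi_j)$ only if $\Ad(\pi_i)\cong\Ad(\pi_j)$. The first fact says that $\Pi_i$ is not dihedral. In the second, $\pi_i$ is a twist of $\pi_j$ by \cite[Theorem 4.1.2]{Ramakrishnan}, so $i=j$. This proves (\ref{notwist}).

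We now describe the local components. The representation $\Pi_i$ is the discrete series of weight two at the real places of $K$, and is Steinberg at the primes dividing $D$. At the complex place its parameter is $(z/|z|)\oplus(z/|z|)^{-1}$, so it is the unitary representation of $\PGL_2(\C)$ which corresponds to harmonic $1$-forms \cite{BW}. In case (a), $\Pi_i$ is unramified at all other primes; we let $\p$ be any one of them, and set $\mu=1$. In case (b), let $\p$ be the prime above $p$, and let $\mu$ be a ramified quadratic character of $K_\p^\times$. The inertia group of $K_\p$ has index two in that of $F_p$, and both $\theta$ and $\theta^{-1}$ restrict to its unique character of order two. Hence in both cases $\Pi_{i,\p}\otimes\mu$ is unramified, and $\Pi_i$ is unramified at all primes not dividing $\p D$. By the Jacquet-Langlands correspondence \cite{JL}, $\Pi_i$ transfers to an automorphic representation $\Pi_i^B$ of $G(\A_K)$. It is trivial at the places where $B$ ramifies, and agrees with $\Pi_i$ at the others.

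Let $\Gamma=\pi_1(Y)\subset G(K)$. This group is finitely generated and has compact closure in $G(\A_{K,f})$. It is therefore contained in a compact open subgroup $U=\prod_v U_v$, where $U_v=G(K_v)$ if $B$ ramifies at $v$, and otherwise $U_v$ is the stabilizer of a vertex or of an unoriented edge in the tree of $\PGL_2(K_v)$. An infinite-dimensional irreducible unramified representation of $\PGL_2(K_v)$ has a non-zero $U_v$-fixed vector in both cases. Indeed, in the case of an edge, let $e\neq0$ be fixed by the stabilizer of an endpoint and let $w\in U_v$ exchange the endpoints. Then $e+we$ is fixed by $U_v$. It is not zero, for otherwise the line through $e$ would be invariant under the vertex stabilizer and under $w$, which together generate $\PGL_2(K_v)$.

It follows that the finite part of $\Pi_i^B$ contains a non-zero vector on which $U$ acts by the character $\chi(u)=\mu(\nr\, u_\p)$, where $\nr$ is the reduced norm. By Matsushima's formula \cite{BW}, this vector gives a non-zero harmonic $1$-form $\omega_i$ on $\Hyp^3\times G(\A_{K,f})$ which belongs to $\Pi_i^B$, is invariant under $G(K)$ on the left, and transforms by $\chi$ under $U$ on the right. Its restriction to $\Hyp^3\times\{1\}$ is a harmonic $1$-form on $Y$ with values in $\C_\chi$. By Hodge theory, it is enough to show that these restrictions are linearly independent.

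Let $\tilde U$ be the preimage of $U$ in $(B\otimes\A_{K,f})^\times$, and let $T$ be the finite group of Hecke characters of $K$ which are trivial on $\nr(\tilde U)$ and on the identity component of $K_\infty^\times$. Its elements have order at most two. By strong approximation, the function
\begin{equation*}
\frac{1}{|T|}\sum_{\eta\in T}\eta\circ\nr
\end{equation*}
is the characteristic function of $G(K)\cdot(\Hyp^3\times U)$. If $\sum_i c_i\omega_i$ vanishes on $\Hyp^3\times\{1\}$, it vanishes on all of this set, and so
\begin{equation*}
\sum_{i}\sum_{\eta\in T}c_i\,(\eta\circ\nr)\,\omega_i=0.
\end{equation*}
The non-zero forms $(\eta\circ\nr)\,\omega_i$ belong to the representations $\Pi_i^B\otimes\eta$, which are pairwise non-isomorphic by (\ref{notwist}). Hence all the $c_i$ vanish.
\end{proof}

\begin{rmk}
The last step fails for a dihedral representation, whose forms may be supported on only half of the components of the adelic quotient. Different components correspond to different maximal lattices in the commensurability class, and we need a bound for each of them.
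\end{rmk}

\vspace{0.3cm}
\section{Counting Hilbert modular forms}
In this section we bound $\nu(F,D)$ and $\nu(F,D,p)$ from below. Throughout, $F$ is a totally real field of degree $n$, discriminant $d$ and class number $h_F$, and $(F,D)\neq(\Q,1)$. We set
\begin{equation}\label{mass}
M=\frac{2\,d^{3/2}\zeta_F(2)}{(2\pi)^{2n}}\prod_{p\mid D}\frac{\N p-1}{2}.
\end{equation}
We denote by $\tau$ the number of Hecke characters of $F$ of order at most two which are unramified at all finite primes and trivial on $F_p^\times$ for all $p\mid D$. It is at most the narrow class number, so $\tau\leq 2^nh_F$.

\begin{lemma}\label{total}
We have $|\cS(F,D)|\geq\frac{3}{32}M-\tau$. Furthermore, there is a constant $C$ depending only on $(F,D)$ such that $|\cS(F,D,p)|\geq M\cdot\N p-C$ for all $p\nmid 2D$.
\end{lemma}

\begin{proof}
There is a quaternion algebra over $F$ which ramifies at the primes dividing $D$, at no other finite prime, and at either all or all but one of the real places, according to parity. It is a division algebra. Let $H$ be its multiplicative group modulo the center, and let $U_0\subset H(\A_{F,f})$ be the normalizer of a maximal order. Its factors are $H(F_p)$ for $p\mid D$, and $\PGL_2(\mathcal{O}_p)$ otherwise. We use the Jacquet-Langlands correspondence and multiplicity one to count representations on $H$; see \cite[Chapters 26 and 39]{Voight} for the mass and area formulas.

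In the definite case, $X=H(F)\backslash H(\A_{F,f})/U_0$ is a finite set, whose points $x$ have finite stabilizers $\Gamma_x$, and $\sum_x|\Gamma_x|^{-1}=M$. The space of functions on $X$ has one line for each element of $\cS(F,D)$, and one for each of the $\tau$ characters above. Hence $|\cS(F,D)|+\tau=|X|\geq M$.

In the indefinite case, $X=H(F)\backslash\big((\C\setminus\R)\times H(\A_{F,f})\big)/U_0$ is a closed oriented hyperbolic $2$-orbifold with $\tau$ components and total area $4\pi M$. The sum of the genera of the components is $|\cS(F,D)|$. Each component is a congruence orbifold, so it has $\lambda_1\geq 3/16$, and Zograf's inequality shows that a component of genus $g$ has area at most $\frac{128\pi}{3}(g+1)$; see \cite{LMR}. Summing over the components, we get $|\cS(F,D)|+\tau\geq\frac{3}{32}M$.

For the second statement let $q=\N p$, which we may assume to be large. If $q\equiv1$ modulo $4$, let $W$ be the principal series representation of $\PGL_2(\mathbb{F}_q)$ induced from a character of order four of $\mathbb{F}_q^\times$ and its inverse. If $q\equiv 3$ modulo $4$, let $W$ be the cuspidal representation attached to a character of order four of $\mathbb{F}_{q^2}^\times/\mathbb{F}_q^\times$. Then $W$ is irreducible and self-dual of dimension $q\pm1$, and its character has absolute value at most $2$ away from the identity. An irreducible representation of $\PGL_2(F_p)$ which contains $W$ on restriction to $\PGL_2(\mathcal{O}_p)$ contains it exactly once, and its parameter restricts to $\theta\oplus\theta^{-1}$ on inertia; this is the depth zero case of the local Langlands correspondence \cite{BH}.

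The representation $W$ of $U_0$ defines a local system $\mathcal{W}$ on the orbifold $X$. In the definite case $|\cS(F,D,p)|\geq\dim H^0(X;\mathcal{W})$. In the indefinite case $2|\cS(F,D,p)|\geq\dim H^1(X;\mathcal{W})$, which is at least minus the Euler characteristic of $\mathcal{W}$. Now $X$ does not depend on $p$, and for $q$ large its finitely many isotropy groups $\Gamma_x$ inject in $\PGL_2(\mathbb{F}_q)$. By the bound on the character,
\begin{equation*}
\left|\dim W^{\Gamma_x}-\frac{\dim W}{|\Gamma_x|}\right|\leq2.
\end{equation*}
Summing over the points of $X$, we get $\dim H^0(X;\mathcal{W})=M\dim W+O(1)$ in the definite case. In the indefinite case, we take the alternating sum over the cells of a fixed triangulation, and find that the Euler characteristic of $\mathcal{W}$ is $-2M\dim W+O(1)$. The result follows.
\end{proof}

\begin{lemma}\label{dihedral}
If $D\neq1$, the sets $\cS(F,D)$ and $\cS(F,D,p)$ contain no dihedral representations. If $D=1$, they contain respectively at most
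\begin{equation*}
2^{n+1}\max_{E} h_{E}\qquad\text{and}\qquad 2^{2n+3}h_F\max_{E}h_{E}
\end{equation*}
of them. Here $E$ ranges over the totally imaginary quadratic extensions of $F$ which are unramified at all finite primes, respectively at all finite primes other than $p$.
\end{lemma}

\begin{proof}
A dihedral representation $\pi$ is induced from a Hecke character $\psi$ of a quadratic extension $E$ of $F$ \cite{LL}. Its local parameters have trivial monodromy, which forces $D=1$. At the real places they are irreducible, so $E$ is totally imaginary, and $\psi$ is $(z/|z|)^{\pm1}$ at each infinite place. This leaves $2^n$ infinity types. Both $E/F$ and $\psi$ are unramified wherever $\pi$ is.

Suppose $\pi\in\cS(F,1)$. The quadratic characters of two possible fields $E$ differ by a character of the class group of $F$, so there are at most $h_F$ such fields. As $\pi$ has trivial central character, the restriction of $\psi$ to $\A_F^\times$ is determined by $E$. Two characters $\psi$ with the same infinity type therefore differ by a character of the class group of $E$ which is trivial on the image of the class group of $F$. The kernel of the map between these class groups has order at most two \cite[Theorem 10.3]{Washington}, so there are at most $2h_E/h_F$ such characters. Multiplying these numbers gives the first bound.

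Suppose $\pi\in\cS(F,1,p)$. As $p$ is odd, there are at most $2^{n+1}h_F$ possible fields $E$. At each of the one or two primes above $p$, the restriction of $\psi$ to inertia is $\theta^{\pm1}$. Once these restrictions and the infinity type are fixed, there are at most $h_E$ choices for $\psi$.
\end{proof}

To compare the two lemmas as $F$ varies, we need three classical estimates. Let $k$ be a number field with $r_1$ real and $r_2$ complex places, absolute discriminant $d_k$, class number $h_k$, regulator $R_k$ and $w_k$ roots of unity. For $s>1$ we have the Brauer-Siegel inequality \cite[Chapter XVI, \textsection 1]{Lang}
\begin{equation}\label{BS}
\frac{h_kR_k}{w_k}\leq s(s-1)\,2^{-r_1}\,\Gamma(s/2)^{r_1}\,\Gamma(s)^{r_2}\left(\frac{d_k}{2^{2r_2}\pi^{r_1+2r_2}}\right)^{s/2}\zeta_k(s),
\end{equation}
and Zimmert \cite{Zimmert} proved that
\begin{equation}\label{reg}
R_k/w_k\geq0.02\,\exp(0.46\,r_1+0.1\,r_2).
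\end{equation}
The third estimate is the unconditional discriminant bound of Odlyzko and Poitou, including the contribution of the primes, in the asymptotic form of \cite[\textsection 3]{TV}. For a prime power $q$, let $N_q\leq n$ be the number of primes of $F$ of norm $q$. Consider a sequence of totally real fields with $d\to\infty$, along which the limits $\alpha=\lim n/\log d$ and $\alpha_q=\lim N_q/\log d$ exist. Then
\begin{equation}\label{odlyzko}
4.1\,\alpha+\sum_q c_q\alpha_q\leq1,\qquad\text{where}\quad c_q=4\log q\sum_{m\geq1}\frac{1}{q^m+1}.
\end{equation}
Here we have rounded down the constant $\log(4\pi e^{1+\gamma})=4.108\ldots$ Summing the first few terms of the series gives
\begin{equation}\label{cq}
c_2\geq2.09,\qquad c_3\geq1.74,\qquad c_q\geq\frac{4\log q}{q}\ \text{ for all }q.
\end{equation}

\begin{prop}\label{uniform}
For all but finitely many pairs $(F,D)$ we have $\nu(F,D)\geq(d\cdot\N D)^{1/6}$.
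\end{prop}

\begin{proof}
If $\pi$ and $\pi\otimes\eta$ both lie in $\cS(F,D)$, then $\eta^2=1$, $\eta$ is unramified at the primes not dividing $D$, and $\eta$ is trivial at those dividing $D$. Hence each twist class has at most $\tau$ elements in $\cS(F,D)$. Denoting by $\Delta$ the number of dihedral elements, Lemma \ref{total} gives
\begin{equation}\label{lower}
\nu(F,D)\geq\frac{M}{\tau}\left(\frac{3}{32}-\frac{\Delta}{M}\right)-1.
\end{equation}
We estimate $\tau/M$ and $\Delta/M$ using (\ref{BS}) with $s=1.1$. All the implied constants below are absolute. Set $\ell_q(s)=-\log(1-q^{-s})$, so that $\log\zeta_F(s)=\sum_qN_q\ell_q(s)$.

By (\ref{BS}) and (\ref{reg}),
\begin{equation*}
\tau\leq2^nh_F\ll\big(\Gamma(0.55)\,\pi^{-0.55}e^{-0.46}\big)^n\,d^{0.55}\,\zeta_F(1.1).
\end{equation*}
We have $\log\big(\Gamma(0.55)\pi^{-0.55}e^{-0.46}(2\pi)^2\big)<3.07$. We also have $\log\frac{2}{q-1}\leq e_q-\frac14\log q$, where $e_2=0.87$, $e_3=0.28$, and $e_q=0$ for $q\geq4$. Comparing with (\ref{mass}), we obtain
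\begin{equation}\label{first}
\log\frac{\tau\,(\N D)^{1/4}}{M}\leq3.07\,n+\sum_qv_qN_q-0.95\log d+O(1),
\end{equation}
where $v_q=\ell_q(1.1)-\ell_q(2)+e_q$.

Suppose that $\Delta\neq0$, so that $D=1$, and let $E$ be one of the fields in Lemma \ref{dihedral}. Then $d_E=d^2$, $\zeta_E(s)\leq\zeta_F(s)^2$ and $w_E\leq8n^2$. Furthermore $R_E\geq2^{n-2}R_F$ by \cite[Proposition 4.16]{Washington}. Applying (\ref{BS}) to $E$ and (\ref{reg}) to $F$, we get
\begin{equation*}
\Delta\ll n^2\big(\Gamma(1.1)\,(2\pi)^{-1.1}e^{-0.46}\big)^n\,d^{1.1}\,\zeta_F(1.1)^2.
\end{equation*}
As $\log\big(\Gamma(1.1)(2\pi)^{0.9}e^{-0.46}\big)=1.144\ldots$, it follows that
\begin{equation}\label{second}
\log\frac{\Delta}{M}\leq1.15\,n+\sum_qu_qN_q-0.4\log d+O(1),
\end{equation}
where $u_q=2\ell_q(1.1)-\ell_q(2)$.

We have $u_2\leq0.97$, $u_3\leq0.6$, $u_4\leq0.43$, and $u_q\leq2/(q^{1.1}-1)\leq2.1/q$ for $q\geq5$. Similarly $v_2\leq1.22$, $v_3\leq0.52$, and $v_q\leq u_q$ for $q\geq4$. By (\ref{cq}), this gives
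\begin{equation}\label{compare}
u_2\leq0.35\,c_2+0.24,\qquad u_q\leq0.35\,c_q\ \ (q\geq3),\qquad v_q\leq0.75\,c_q\ \ (q\geq2).
\end{equation}

Suppose now that the proposition fails for an infinite sequence of distinct pairs. If $d$ is bounded along a subsequence, we may assume by Hermite's theorem that $F$ is fixed and $\N D\to\infty$. Then eventually $\Delta=0$, and by (\ref{first}) the ratio $M/\tau$ is at least a constant times $(\N D)^{1/4}$. By (\ref{lower}), this is a contradiction.

Hence $d\to\infty$. As $N_q\leq n\ll\log d$ by Minkowski's bound, we may pass to a subsequence along which the limits $\alpha$ and $\alpha_q\leq\alpha$ exist. As $u_q$ and $v_q$ are $O(q^{-1.1})$, we can divide (\ref{first}) and (\ref{second}) by $\log d$ and take the limit term by term. By (\ref{odlyzko}) and (\ref{compare}),
\begin{align*}
3.07\,\alpha+\sum_qv_q\alpha_q&\leq0.75\Big(4.1\,\alpha+\sum_qc_q\alpha_q\Big)\leq0.75,\\
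1.15\,\alpha+\sum_qu_q\alpha_q&\leq1.39\,\alpha+0.35\sum_qc_q\alpha_q\leq0.35.
\end{align*}
Therefore $M/\tau\geq d^{0.2-o(1)}(\N D)^{1/4}$ and $\Delta/M\leq d^{-0.05+o(1)}$ along our sequence. By (\ref{lower}), this is again a contradiction.
\end{proof}

\begin{prop}\label{ramified}
For a fixed pair $(F,D)\neq(\Q,1)$ there is a constant $c>0$ such that $\nu(F,D,p)\geq c\cdot\N p$ for all but finitely many $p$.
\end{prop}

\begin{proof}
The fields $E$ in Lemma \ref{dihedral} have degree $2n$ and discriminant at most $d^2\,\N p$. By (\ref{BS}) and (\ref{reg}), the set $\cS(F,D,p)$ therefore contains $O(\N p^{0.55})$ dihedral elements, the constant depending on $F$. By Lemma \ref{total}, it contains at least $M\cdot\N p-C$ elements in all. If $\pi$ and $\pi\otimes\eta$ both lie in it, then $\eta^2=1$ and $\eta$ is unramified at all finite primes other than $p$. There are at most $2^{n+1}h_F$ such characters, and the result follows.
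\end{proof}

\vspace{0.3cm}
\section{Applications and examples}
Theorem \ref{fields} follows immediately from Proposition \ref{criterion}(a) and Proposition \ref{uniform}, as an $L$-space is by definition a rational homology sphere.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $b\geq 0$. We claim that, outside finitely many symmetric classes, every manifold $Y$ admits a homomorphism $\chi:\pi_1(Y)\to\{\pm1\}$, possibly trivial, with
\begin{equation}\label{twisted}
\dim H^1(Y;\C_\chi)>b.
\end{equation}
By Theorem \ref{fields}, this holds with $\chi=1$ unless the base $(F,D)$ lies in a finite set. Fix a base in this set. By Proposition \ref{ramified} there is a finite set $P$ of primes of $F$, containing the divisors of $2D$, such that $\nu(F,D,p)>b$ for all $p\notin P$. If $K/F$ ramifies at a finite prime outside $P$, then (\ref{twisted}) follows from Proposition \ref{criterion}(b). There are only finitely many quadratic extensions $K$ of $F$ which are unramified at all finite primes outside $P$, and $K$ and $D$ determine the algebra $B$. This proves the claim.

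Suppose that (\ref{twisted}) holds. The cover of $Y$ corresponding to the kernel of $\chi$ has degree at most two and $b_1>b$. Let $\Z_\chi$ be the integral local system defined by $\chi$. Its reduction modulo $2$ is trivial, so the universal coefficient theorem gives $\dim H_1(Y;\Z/2)>b$. Finally, a non-torsion class in $H^1(\pi_1(Y);\Z_\chi)$ defines a simplicial action of $\pi_1(Y)$ on the line without a global fixed point. Thus $\pi_1(Y)$ splits non-trivially, and $Y$ contains an embedded incompressible surface \cite[\textsection 2]{Shalen}. As $Y$ is irreducible, it is Haken.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fourdim}]
An arithmetic hyperbolic $4$-manifold defined over $F$ has fundamental group commensurable with $PO(Q;\mathcal{O}_F)$, for a quadratic form $Q$ in five variables over $F$. Let $Y$ be an immersed totally geodesic hypersurface. A finite-index subgroup of $\pi_1(Y)$ lies in $O(Q;\mathcal{O}_F)$ and fixes the normal vector of the corresponding hyperplane. Its fixed subspace in $\R^5$ is the line spanned by this vector, which is therefore defined over $F$. Hence $Y$ is of simplest type, defined by the restriction of $Q$ to a hyperplane of $F^5$. If $F$ does not occur in the list of Theorem \ref{fields}, then $b_1(Y)\geq d_F^{1/6}>0$.
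\end{proof}

Exceptions do occur in both theorems. The Fibonacci manifold $M_5$ used in \cite{AL} is an $L$-space and a $\Z/2$-homology sphere, of simplest type over $\Q(\sqrt5)$. The Seifert-Weber dodecahedral space is also of simplest type; it is non-Haken \cite{BRT} and an $L$-space \cite{LinLip}.

In the other direction, a single modular form excludes infinitely many commensurability classes. The elliptic curve $X_0(11)$ has split multiplicative reduction at $11$, so $\nu(\Q,11)\geq1$. By Proposition \ref{criterion}, there is no rational homology sphere with base $(\Q,11)$, for any of the imaginary quadratic fields $K$ in which $11$ splits. Similarly, Tate's elliptic curve over $\Q(\sqrt{29})$ has everywhere good reduction, and it is modular \cite{FLS}. The corresponding representation is not dihedral by Lemma \ref{dihedral}, as this field has narrow class number one. So there is no rational homology sphere with base $(\Q(\sqrt{29}),1)$.

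\begin{rmk}
The proof of Proposition \ref{criterion} does not use that $\Gamma$ is torsion-free. Hence Theorem \ref{fields} and the inequality (\ref{twisted}) hold for all closed orientable orbifolds in the commensurability classes in question.
\end{rmk}

\section{Conclusion}
We end with some questions which our method leaves open.
\begin{enumerate}
\item Fix a base with $\nu(F,D)=0$. Are there infinitely many commensurability classes with this base which contain a rational homology sphere, or an $L$-space? By Theorem \ref{fields}, the question of Agol and Lin reduces to finitely many such bases.
\item Can one list the pairs with $\nu(F,D)=0$, and the classes of simplest type which contain a non-Haken manifold? This would require an explicit form of the inequality (\ref{odlyzko}).
\item Does Corollary \ref{fourdim} hold for non-separating embedded $L$-spaces which are not totally geodesic? This would limit the construction of \cite{AL} in all its forms, and not only the geodesic one, to finitely many fields.
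\item Are there infinitely many commensurability classes of non-Haken arithmetic hyperbolic $3$-manifolds? By our results, all but finitely many of them would differ from their mirror image.
\end{enumerate}

\vspace{0.3cm}

\end{document}
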